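# The Feder–Gitler conjecture at odd primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feder and Gitler conjectured in 1973 that their K-theoretic congruences characterize the degrees of self-maps of $\mathbb HP^n$. The conjecture was known for $n\le 5$. We prove it at every odd prime for every $n$, and deduce the integral conjecture for all odd degrees. At the prime 2 we replace the known linear divisibility bound by a logarithmic one. The starting point is Tsutaya's delooping of the evaluation fibration on a mapping space from a projective space.

## 1. Results

A self-map of $\mathbb HP^n$ has *degree* $k$ if it multiplies $H^4$ by $k$. Let $R_n$ be the set of degrees that occur. Since $\mathbb HP^n=B_nS^3$, we have $k\in R_n$ exactly when the $k$-th power map of $S^3$ is an $A_n$-map ([St]; [Ts, Theorem 6.1]). Put
$$C_m(k)=\frac{2}{(2m)!}\prod_{i=0}^{m-1}(k-i^2).$$
Let $FG_n$ be the set of integers $k$ such that, for $1\le m\le n$, the number $C_m(k)$ is an integer, and is even when $m$ is even. Feder and Gitler [FG] proved $R_n\subset FG_n$; see [CG] for another proof.

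**Conjecture (Feder–Gitler).** $R_n=FG_n$.

The conjecture can be studied one prime at a time.

### Previous results

- The case $n=2$ is due to Arkowitz and Curjel [AC], $n=3$ to McGibbon [Mc2], and $n=4,5$ to Granja [Gr]. The case $n=\infty$ follows from Sullivan's maps [Su]. McGibbon proved a stable version [Mc1].
- At an odd prime $p$, the conjecture was known for $n<(2p+1)(p-1)/2$ [Gr, §4].
- Granja reduced the conjecture at $p$ to realizing all multiples of $p^{e(p,n)}$, where $e(p,n)$ grows logarithmically in $n$. For large $n$ he realized all multiples of $p^{f(p,n)}$, where $f$ grows linearly: $f(p,n)=\lceil (2n-2)/(p-1)\rceil-1$ for odd $p$, and $f(2,n)=4\lfloor n/2\rfloor-3$.

### New results

**Theorem A.** *The Feder–Gitler conjecture holds at every odd prime $p$, for every $n$. That is, if $k\in\mathbb Z_{(p)}$ and $C_m(k)\in\mathbb Z_{(p)}$ for all $m\le n$, then $\mathbb HP^n_{(p)}$ has a self-map of degree $k$.*

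For example, at $p=3$ and $n=100$, the previous bound realized the multiples of $3^{98}$. Theorem A realizes the multiples of $3^8$, which is optimal.

**Theorem B.** *Let $2^r\le n<2^{r+1}$ with $r\ge1$, and let $k\in FG_n$. If $k$ is odd or divisible by $8^r$, then $k\in R_n$. In particular, for odd $k$ and every $n$, the $k$-th power map of $S^3$ is an $A_n$-map if and only if $k\in FG_n$.*

We do not settle the conjecture at the prime 2. Every even $k\in FG_n$ has $v_2(k)\ge 2r+1$ [Gr, §2]. So the cases left open are those with $n\ge6$ and $2r+1\le v_2(k)<3r$.

Theorem A follows from a statement about all even complexes. For odd $p$, define an increasing sequence by
$$n_{2j}=p^j\,\frac{p+1}{2},\qquad n_{2j+1}=p^{j+1}\qquad(j\ge0).$$

**Theorem C.** *Let $p$ be odd, and let $X$ be a finite complex with only even-dimensional cells and $\dim X<4n_a$. Then every class in $p^aH^4(X;\mathbb Z_p)$ is the pullback of the generator under a map $X\to(\mathbb HP^\infty)^\wedge_p$.*

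The dimension bound is sharp, as $X=\mathbb HP^{n_a}$ shows (see §8).

### Method

Tsutaya identifies the pointed mapping space $\mathrm{Map}_*(B_nG,BG)$ with a monoid of $A_n$-maps. He deduces that the evaluation fibration, on the components of equivalences, is principal [Ts, Theorem 7.4]. We apply this to $B_1S^3=S^4$.

Principality and the exponent theorem for $S^3$ give an action of $\Omega S^5$ on a component of $\mathrm{Map}(S^4,\mathbb HP^\infty)$. Evaluating an orbit gives a map $\Omega S^5\to\mathbb HP^\infty$ with a strong extension property (§3). We then map a skeleton of $X$ to $\Omega S^5$, keeping control of the obstruction to extending that map (§§4–5). Finally we show that the composite to $\mathbb HP^\infty$ extends over $X$ (§6).

The reduction to divisible degrees is Granja's, and the use of roots of unity goes back to Sullivan. As I recall, F. Cohen asked about essential maps $\Omega S^5\to\mathbb HP^\infty$. No novelty is claimed for the existence of such a map by itself.

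## 2. Conventions and inputs

Fix a prime $p$. Put $q=p$ if $p$ is odd, and $q=4$ if $p=2$.

In §§2–7, spaces and spectra are $p$-completed, and colimits are followed by completion. Write $Y=\mathbb HP^\infty$, so that $\Omega Y\simeq S^3$. Brackets $[-,-]$ denote pointed homotopy classes, and $[k]$ is the degree $k$ self-map of a sphere. A *complex with cells in $[c,c']$* is built from a point by attaching finitely many cells with dimensions in that range.

We use two exponent theorems.

**(E1)** There is a map $\kappa:\Omega^2S^5\to S^3$ whose composite with the double suspension $E^2:S^3\to\Omega^2S^5$ is the $p$-th power map of $\Omega^2S^5$. See [CMN] for $p\ge5$, [Ne] for $p=3$, and [Ri] for $p=2$. Comparing degrees gives $\kappa E^2\simeq[p]$.

**(E2)** For odd $p$, the $p$-th power map of $\Omega^2S^3$ factors through $S^1$ [CMN, Ne]. For $p=2$, the fourth power map of the identity component $\Omega^3_0S^3$ is null [Co]. Consequently:

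- for odd $p$, the group $[\Sigma^2K,S^3]$ is killed by $p$ if $K$ is simply connected;
- for every $p$, the group $[\Sigma^3K,S^3]$ is killed by $q$ if $K$ is connected.

In particular, $q$ kills $[B,\Omega^jS^3]$ for every pointed $B$ and every $j\ge4$.

The sphere $S^3$ is an H-space, and so is $S^5$ when $p$ is odd. For maps from a suspension into these H-spaces, composition with $[k]$ is multiplication by $k$.

## 3. An action on the mapping space

Let $\iota:S^4\to Y$ be the bottom cell. Let $\mathcal M$ be its component in the unpointed mapping space $\mathrm{Map}(S^4,Y)$. The case $n=1$ of [Ts, Theorem 7.4] gives a fibre sequence
$$\mathcal M\xrightarrow{\ \mathrm{ev}\ }Y\longrightarrow B\mathcal F.\tag{1}$$
Here $\mathcal F$ is the monoid of pointed degree-one self-maps of $S^3$, so $\mathcal F\simeq\Omega^3_0S^3$ as a space. We have passed to the identity component, as we may because $Y$ is simply connected. By adjunction, each $m\in\mathcal M$ supplies a pointed equivalence $S^3\to\Omega_{\mathrm{ev}(m)}Y$.

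**Proposition 3.1.** *There is a map $v:S^4\times\mathcal M\to\mathcal M$ with $v(*,m)=m$, such that $\mathrm{ev}\circ v$ is homotopic to $(z,m)\mapsto m([q]z)$.*

*Proof.* The map $(z,m)\mapsto m(z)$ defines a class $\tau\in\pi_4(\mathrm{Map}(\mathcal M,Y),\mathrm{ev})$. By (1), there is an exact sequence
$$\pi_4(\mathrm{Map}(\mathcal M,\mathcal M),\mathrm{id})\to\pi_4(\mathrm{Map}(\mathcal M,Y),\mathrm{ev})\to\pi_4(\mathrm{Map}(\mathcal M,B\mathcal F),*).$$
The last group is $[\mathcal M_+,\Omega^6S^3]$, which is killed by $q$. So $q\tau$ lifts to the first group. ∎

Let $\mathcal E\to S^5$ be the fibration with fibre $\mathcal M$ and clutching map $v$. Transport gives an action $(s,m)\mapsto s\cdot m$ of $J=\Omega S^5$ on $\mathcal M$, which restricts to $v$ on $S^4\subset J$. Define
$$\exp:J\to Y,\qquad \exp(s)=\mathrm{ev}(s\cdot\iota).$$
Put $v_0=v(-,\iota)$. Then $\mathrm{ev}\circ v_0\simeq\iota\circ[q]$, so $\exp$ has degree $q$ on $\pi_4$.

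For a pointed map $f:T\to S^5$, let $P(T)$ be its homotopy fibre. It contains $P(*)=J$. A pointed lift $\ell:T\to\mathcal E$ of $f$ gives, by transport, a map $\hat\ell:P(T)\to\mathcal M$ compatible with the actions of $J$. Thus $\mathrm{ev}\circ\hat\ell$ extends $\exp$.

Suppose that $f$ is extended to a mapping cone $T'=T\cup CW$. The cone lines define a map $\alpha:W\to P(T)$. The composite
$$\phi=\hat\ell\alpha:W\to\mathcal M$$
is the obstruction to extending the lift $\ell$ over $T'$. If $T=*$ and $f=\Sigma\gamma$ for some $\gamma:W\to S^4$, then $\phi=v_0\gamma$.

The next lemma shows that, to extend $\exp$, it is enough for this obstruction to vanish in $Y$.

**Lemma 3.2.** *If $W$ is a suspension and $\mathrm{ev}\circ\phi$ is null, then $\exp$ extends over $P(T')$.*

*Proof.* The space $P(T')$ is the homotopy pushout of
$$J\longleftarrow J\times W\longrightarrow P(T),$$
where the maps are the projection and $(s,w)\mapsto s\cdot\alpha(w)$. Call a map $B\times W\to Y$ *constant along $W$* if it factors, up to homotopy, through the projection to $B$. It suffices to show that
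$$\Phi:J\times W\to Y,\qquad\Phi(s,w)=\mathrm{ev}(s\cdot\phi(w)),$$
is constant along $W$.

Write $W=\Sigma W'$. For any $B$, the restriction fibration
$$\mathrm{Map}(B\times W,Y)\to\mathrm{Map}(B,Y)\tag{2}$$
has a section, induced by the projection. A lift of $b:B\to Y$ to $\mathcal M$ trivializes the family of loop spaces $\Omega_{b(-)}Y$. It therefore identifies the fibre of (2) over $b$ with $\mathrm{Map}_*(B_+\wedge W',S^3)$, naturally in $B$. Because (2) has a section, a point of this fibre is constant along $W$ exactly when its class in $[B_+\wedge W',S^3]$ is zero.

The map $\Phi(-,*)=\exp$ has the lift $s\mapsto s\cdot\iota$. So $\Phi$ defines a class
$$\delta\in[J_+\wedge W',S^3]=[\Sigma J_+\wedge W',Y].$$
Let $J_i$ be the James filtration of $J$, and let $\delta_i$ be the restriction of $\delta$ to $J_i$. By the James splitting, it suffices to show that every $\delta_i$ vanishes. The hypothesis says that $\delta_0=0$.

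Suppose $\delta_i=0$, and consider
$$\Psi:S^4\to\mathrm{Map}(J_i\times W,Y),\qquad\Psi(z)(s,w)=(s\cdot\phi(w))(z).$$
Its value at the base point is $\Phi|_{J_i\times W}$, which is constant along $W$. Hence $\Psi$ is freely homotopic to a map based on the section of (2). The relevant fourth homotopy group splits as
$$\pi_4(\mathrm{Map}(J_i,Y),\exp)\ \oplus\ [(J_i)_+\wedge W',\Omega^4S^3].$$
The second summand is killed by $q$. Thus $\Psi\circ[q]$, viewed as a map $S^4\times J_i\times W\to Y$, is constant along $W$.

Let $\mu:S^4\times J_i\to J_{i+1}$ be the multiplication. By Proposition 3.1, $\Phi\circ(\mu\times1)\simeq\Psi\circ[q]$. Therefore $\mu^*\delta_{i+1}=0$. The James splitting gives a right homotopy inverse of $\Sigma\mu_+$, so $\delta_{i+1}=0$. ∎

For a subcomplex $X'\subset X$, let $\partial:X/X'\to\Sigma X'$ be the connecting map.

**Lemma 3.3.** *Let $\lambda:\Sigma X'\to S^5$ have adjoint $\lambda^\flat:X'\to J$. Suppose that $\lambda\partial$ factors through a map $T\to S^5$ for which $\exp$ extends over $P(T)$. Then $\exp\circ\lambda^\flat$ extends over $X$.*

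*Proof.* The composite $X\to X/X'\to\Sigma X'\to S^5$ has a canonical nullhomotopy. This gives a map $X\to P(X/X')$ extending $\lambda^\flat$. Compose it with $P(X/X')\to P(T)\to Y$. ∎

## 4. Weights and stable maps

In §§4–6, $p$ is odd and $h=(p-1)/2$. Let $\Gamma\subset\mathbb Z_p^\times$ be the group of $(p-1)$-st roots of unity. Let $\Delta$ be its subgroup of squares, of order $h$.

For $G=\Gamma$ or $\Delta$, a $\mathbb Z_p[G]$-module has *weight* $i$ if each $\omega\in G$ acts as $\omega^i$. Weights are taken modulo $|G|$. Every module is a direct sum of modules of a single weight.

"Equivariant" is meant in the homotopy coherent sense, that is, for Borel constructions over $BG$. Since $|G|$ is prime to $p$, obstruction theory gives two facts.

**(W1)** A $G$-invariant pointed homotopy class of maps out of a suspension has an equivariant representative, unique up to equivariant homotopy. Indeed, the homotopy groups of its component in the mapping space are $\mathbb Z_{(p)}$-modules, so they have no higher $G$-cohomology.

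**(W2)** Consider an equivariant lifting problem for a pair $(T',T)$ and a fibration with fibre $U$, all spaces being pointed, simply connected and of finite type. If no weight occurs in both $H_*(T',T;\mathbb F_p)$ and $\pi_*U$, then the problem has a solution. Indeed, the obstruction groups $H^{i+1}(T',T;\pi_iU)^G$ vanish.

The group $\Gamma$ acts on $S^1=K(\mathbb Z_p,1)$, and hence on $S^j$ through one smash coordinate. For $j\ge3$, different choices of coordinate are equivalent by a permutation of degree one. The map $[p]$ is equivariant. The groups $\pi_*S^3$ and $\pi_*S^5$ have weight 1, because these spheres are H-spaces.

The idempotents of $\mathbb Z_p[\Gamma]$ split any spectrum with $\Gamma$-action into weight summands. For a pointed $\Gamma$-space $V$, let $LV$ be the weight 1 summand of $\Sigma^\infty V$. Let $\theta:V\to\Omega^\infty LV$ be adjoint to the projection.

Let $E$ be a $(c-1)$-connected spectrum, with $c\ge2$. Then $\Sigma^\infty\Omega^\infty E$ is the limit of a natural tower with layers $D_iE=(E^{\wedge i})_{h\Sigma_i}$, and the map to the first stage is the counit [AK]. The layer $D_iE$ is $(ic-1)$-connected.

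If $E$ has weight 1, then $D_iE$ has weight $i$ for $i<p$. So the layers with $2\le i<p$ contribute nothing in weight 1. Let $R(E)$ be the fibre of the counit $\epsilon:L\Omega^\infty E\to E$. We obtain:

**(W3)** $R(E)$ is $(pc-1)$-connected. For $i<(p+1)c$, the group $\pi_iR(E)$ is a summand of $\pi_iD_pE$.

**Lemma 4.1.** *Let $V$ be a $(c-1)$-connected $\Gamma$-space of finite type, with $c\ge2$, whose homotopy groups have weight 1. Then $\theta$ is $(pc-1)$-connected.*

*Proof.* Since $\epsilon\circ L\theta=\mathrm{id}$, the cofibre of $L\theta$ is $R(LV)$. By (W3), the relative mod $p$ homology of $\theta$ has no weight 1 part below degree $pc$.

All relative homotopy groups of $\theta$ have weight 1. By the Hurewicz theorem, the first nonzero one gives nonzero relative mod $p$ homology of weight 1 in the same degree. That degree is therefore at least $pc$. ∎

Let $S$ be $S^3$ or $S^5$, and let $S_c$ be its $(c-1)$-connected cover. If $Z$ has cells in $[c,pc-2]$, Lemma 4.1 gives a bijection
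$$[Z,S]=[Z,S_c]\cong[\Sigma^\infty Z,LS_c].\tag{3}$$
Thus a *stable* map $t:Z\to Z'$ between two such complexes induces a function $t^*:[Z',S]\to[Z,S]$. This is functorial, and it is ordinary precomposition when $t$ is a map of spaces. Moreover:

- $t^*$ does not depend on the admissible value of $c$;
- $t^*([p]\circ f)=[p]\circ t^*f$;
- $(\Sigma^2t)^*(\Sigma^2g)=\Sigma^2(t^*g)$ for $g:Z'\to S^3$.

These follow from naturality of $\theta$ for, respectively, the equivariant maps between connected covers, the map $[p]$, and the map $\Sigma^2(S^3_c)\to S^5_{c+2}$.

**Lemma 4.2.** *Let $E$ be a finite spectrum with cells in $[c,c']$, where $c\ge2$. Assume one of the following:*

1. *$c'\le pc$;*
2. *all cells are even, $c\ge2p$, and $c'\le pc+2p-4$.*

*Then $E$ is a retract of $\Sigma^\infty K$ for a complex $K$ with cells in $[c,c']$.*

*Proof.* Give $E=\Sigma^{-1}E\wedge S^1$ the action of weight 1. It suffices to find a nonequivariant section of $\epsilon$. By cellular approximation, such a section factors through the suspension spectrum of the $c'$-skeleton $K$ of $\Omega^\infty E$.

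The obstructions to a section lie in $H^{i+1}(E;\pi_iR(E))$. In case 1 they vanish by (W3). In case 2 it suffices, again by (W3), to show that $\pi_iD_pE=0$ for odd $i<pc+2p-3$.

With $\mathbb F_p$ coefficients,
$$H_*(D_pE)=H_*(\Sigma_p;H_*(E)^{\otimes p}).$$
The coefficient module lies in even degrees at least $pc$. It is a sum of permutation modules, whose stabilizers are either $\Sigma_p$ or of order prime to $p$. Also $H_j(\Sigma_p;\mathbb F_p)=0$ for $0<j<2p-3$. So $D_pE$ has no odd homology below degree $pc+2p-3$.

In that range the Hurewicz map to $\mathbb Z_p$-homology is an isomorphism, because the first nonzero positive stable stem is $2p-3$. This proves the claim. ∎

**Lemma 4.3.** *Let $K$ have cells in $[c,c']$, with $c\ge4$ and $c'-2\le p(c-2)$. Then $[p]\circ g$ is null for every $g:K\to S^3$.*

*Proof.* Apply case 1 of Lemma 4.2 to $\Sigma^{-2}\Sigma^\infty K$. We obtain stable maps $\sigma:K\to\Sigma^2K_0$ and $\rho:\Sigma^2K_0\to K$ with $\rho\sigma=1$, where $K_0$ has cells in $[c-2,c'-2]$. Since $c'\le pc-2$, the bijection (3) applies, and
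$$[p]\circ g=\sigma^*([p]\circ\rho^*g).$$
This is zero by (E2). ∎

## 5. Maps from skeleta to $\Omega S^5$

Put $d_a=4n_a$. Then
$$d_{a+2}=pd_a,\qquad d_{a+1}\le(h+1)d_a,\qquad d_{a+1}-5\le p(d_a-4).\tag{4}$$
The first two relations are immediate. For the third, use $d_a\ge2p+2$ to get
$$p(d_a-4)-d_{a+1}+5\ \ge\ hd_a-4p+5\ \ge\ (p-2)^2.$$

Let $X$ be a finite complex whose cells, apart from the base point, are even and of dimension at least 4. Let $X_a$ be its $(d_a-2)$-skeleton. Fix $x\in H^4(X;\mathbb Z_p)$, and note that $H^4(X)\cong H^4(X_a)$ for all $a$.

**Proposition 5.1.** *For each $a\ge0$ there is a map $\lambda_a:\Sigma X_a\to S^5$ with the following properties.*

1. *It pulls back the generator to the suspension of $p^ax$.*
2. *The map $o_a=\lambda_a\partial:X_{a+1}/X_a\to S^5$ has the form $t^*(\Sigma^2g)$. Here $T$ is a complex with cells in $[d_a-2,d_{a+1}-4]$, the map $g:T\to S^3$ is a map of spaces, and $t:X_{a+1}/X_a\to\Sigma^2T$ is a stable map.*

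*Proof.* For $a=0$, we have $\dim\Sigma X_0\le2p+1$ and $\pi_iS^5=0$ for $5<i<2p+2$. So $\lambda_0$ exists. The complex $X_1/X_0$ has cells in $[2p+2,4p-2]$. By the Freudenthal theorem it is $\Sigma^2T$, where $T$ has cells in $[2p,4p-4]$. The map $E^2:S^3\to\Omega^2S^5$ is $(4p-3)$-connected, so $o_0$ is a double suspension.

Now assume the statement for $a$. Write $d=d_a$ and $d'=d_{a+1}$, and put
$$Z=X_{a+2}/X_a,\qquad Z'=X_{a+1}/X_a,\qquad o=\lambda_a\partial:Z\to S^5.$$
The complex $Z$ has even cells in $[d,pd-2]$, and $o|_{Z'}=o_a$.

Since $pd-4=p(d-2)+2p-4$, case 2 of Lemma 4.2 applies to $\Sigma^{-2}\Sigma^\infty Z$. It gives a complex $K$ with cells in $[d-2,pd-4]$ and stable maps
$$Z\xrightarrow{\ \sigma\ }\Sigma^2K\xrightarrow{\ \rho\ }Z,\qquad\rho\sigma=1.$$
Let $K'$ be the $(d'-3)$-skeleton of $K$. Then $Z'$ and $\Sigma^2K'$ are the $(d'-1)$-skeleta of $Z$ and $\Sigma^2K$. By cellular approximation, $\rho$ and $\sigma$ induce stable maps
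$$\rho':\Sigma^2K'\to Z',\qquad\bar\sigma:Z/Z'\to\Sigma^2(K/K').$$

Put $u=\rho^*o:\Sigma^2K\to S^5$. Let $b:K\to S^3$ be the composite of its adjoint with $\kappa$. By (E1),
$$\Sigma^2b=[p]\circ u.$$
By the inductive hypothesis,
$$u|_{\Sigma^2K'}=(t\rho')^*(\Sigma^2g)=\Sigma^2g',\qquad\text{where } g'=(\Sigma^{-2}(t\rho'))^*g.$$
The map $g':K'\to S^3$ is defined because (4) gives $d'-3\le p(d-2)-2$. It follows that
$$b|_{K'}=\kappa E^2g'=[p]\circ g'.$$
This is null by Lemma 4.3 and (4). So $b$ factors through a map $\bar g:K/K'\to S^3$.

Define $\bar o=\bar\sigma^*(\Sigma^2\bar g):Z/Z'\to S^5$. Its pullback to $Z$ is
$$\sigma^*(\Sigma^2b)=[p]\circ\sigma^*\rho^*o=[p]\circ\lambda_a\circ\partial.$$
The space $\Sigma X_{a+1}$ is the homotopy pushout of
$$\Sigma X_a\xleftarrow{\ \partial\ }Z\longrightarrow Z/Z'.$$
Hence $[p]\circ\lambda_a$ and $\bar o$ combine to give $\lambda_{a+1}:\Sigma X_{a+1}\to S^5$ with $o_{a+1}=\bar o$. Property 1 holds because $\lambda_{a+1}$ extends $[p]\circ\lambda_a$. Property 2 holds because $K/K'$ has cells in $[d_{a+1}-2,d_{a+2}-4]$. ∎

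## 6. Proof of Theorem C

Collapsing the 2-skeleton does not change $H^4$, so we may take $X$ as in §5. If $\dim X<d_0$, then $\dim X\le2p$. In that case the theorem follows from $\pi_iY=0$ for $4<i<2p+1$.

It remains to assume $X=X_{a+1}$ and to realize $p^{a+1}x$. Take $\lambda_a,g,t,T$ from Proposition 5.1, and put $d=d_a$ and $Z=X/X_a$. The map $\exp\circ\lambda_a^\flat$ realizes $p^{a+1}x$ on $X_a$. We will extend it over $X$. By Lemma 4.3 and (4),
$$[p]\circ g\simeq *.\tag{5}$$

**Step 1: factoring the obstruction.** Let $\Gamma$ act on $W_1=S^1\wedge T$ through $S^1$. Then $\gamma=1\wedge g:W_1\to S^4$ is equivariant. Put $A=\Sigma W_1$. This space is $(d-1)$-connected, and its reduced homology has weight 1.

Let $*=F_0\subset F_1\subset F_2\subset\cdots$ be May's filtration of $\Omega^\infty\Sigma^\infty A$ [Ma]. We have $F_1\simeq A$ and $F_i/F_{i-1}\simeq D_iA$. The space $D_iA$ is $(id-1)$-connected, and for $i<p$ its reduced homology has weight $i$.

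Each stage is an equivariant mapping cone:
$$F_i\simeq F_{i-1}\cup CW_i,\qquad W_i\simeq E\Sigma_{i+}\wedge_{\Sigma_i}\bigl(S^{i-1}\wedge W_1^{\wedge i}\bigr).$$
To see this, recall that $F_i$ is obtained by attaching $E\Sigma_{i+}\wedge_{\Sigma_i}A^i$ along the fat wedge. In turn, $A^i$ is obtained from its fat wedge by attaching the contractible space $(CW_1)^i$ along the $i$-fold join of $W_1$. Each $W_i$ is nonequivariantly a suspension, since the diagonal of $(S^1)^{\wedge i}$ gives a $\Sigma_i$-fixed suspension coordinate.

Let $V=S^5_d$, and lift $\Sigma\gamma$ to an equivariant map $A\to V$. Its composite with $\theta$ extends to an equivariant infinite loop map
$$\Omega^\infty\Sigma^\infty A\to\Omega^\infty LV.$$
The fibre of $\theta$ has homotopy of weight 1, while $H_*(F_h,A)$ has only the weights $2,\dots,h$ modulo $p-1$. By (W2), the restriction to $F_h$ lifts equivariantly to $V$, extending the given map on $A$. Let $f:F_h\to V\to S^5$ be the result.

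By (4), $\dim Z\le(h+1)d-2$. So the adjoint of $t$ factors through a map $\bar t:Z\to F_h$. By the definition of $t^*$ in (3),
$$f\bar t\simeq t^*(\Sigma^2g)=o_a.$$
By Lemma 3.3, it now suffices to extend $\exp$ over $P(F_h)$.

**Step 2: making $\mathcal E$ equivariant.** By Sullivan [Su], $Y$ is the completion of the homotopy orbit space $K(\mathbb Z_p,2)_{h\{\pm1\}}$. So $\Gamma/\{\pm1\}$ acts on $Y$, with $\omega$ acting by degree $\omega^2$. Identify this quotient with $\Delta$ by squaring, and use a homotopy fixed point as the base point. Then $\pi_*Y=\pi_{*-1}S^3$ has $\Delta$-weight 1.

Let $\Delta$ act on $\mathcal M$ by conjugation. By (W1), we may take $\iota$ to be a fixed point. The fibre of $\mathrm{ev}$ is a component of $\mathrm{Map}_*(S^4,Y)$, whose homotopy has weight $1-1=0$. Thus $\pi_*\mathcal M$ has only the weights 0 and 1.

The class $\tau\in[S^4,\mathrm{Map}(\mathcal M,Y)]$ of Proposition 3.1 is invariant, where $\Delta$ acts on both source and target. Averaging a preimage of $p\tau$ and applying (W1), we may choose $v$ equivariantly. Then $\mathcal E\to S^5$ is a $\Delta$-equivariant fibration.

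**Step 3: extending $\exp$.** Suppose first that $p=3$, so $h=1$ and $F_h=\Sigma W_1$. The obstruction is $\phi=v_0\gamma$. Its evaluation is $\iota\circ[p]\circ\Sigma g$, which is null by (5). Lemma 3.2 gives the required extension.

Now let $p\ge5$. Then $\pi_6S^3=\pi_7S^3=0$, so $\mathrm{ev}$ induces an isomorphism on $\pi_4$. Hence $v_0=v_1\circ[p]$ for some $v_1:S^4\to\mathcal M$. By (5), $v_0\gamma$ is null, and by (W1) it is equivariantly null. So $f|_{F_1}$ lifts equivariantly to $\mathcal E$.

The homology $H_*(F_{h-1},F_1)$ has only the weights $2,\dots,h-1$ modulo $h$. None of these occurs in $\pi_*\mathcal M$. By (W2), the lift extends equivariantly over $F_{h-1}$.

The last obstruction $\phi:W_h\to\mathcal M$ is equivariant. The reduced homology of $W_h$ has weight $h\equiv0$, whereas $\pi_*Y$ has weight $1$. These weights differ because $h\ge2$. Applying (W2) to the pair $(CW_h,W_h)$ and the fibration $Y\to *$ shows that $\mathrm{ev}\circ\phi$ is null. Lemma 3.2 extends $\exp$ over $P(F_h)$. ∎

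## 7. The prime 2

**Proposition 7.1.** *Let $p=2$ and $r\ge1$. Every element of $8^r\mathbb Z_2$ is the degree of a map $\mathbb HP^{2^{r+1}-1}\to Y$.*

*Proof.* Put $N=2^r$ and $Z=\mathbb HP^{2N-1}/\mathbb HP^{N-1}$. This is the Thom space of $N$ copies of the tautological bundle over $\mathbb HP^{N-1}$. The only obstruction to five independent real sections of that bundle is $w_{4N-4}$, which vanishes because $\binom{N}{N-1}$ is even. So $Z=\Sigma^2K$, where $K$ is the triple suspension of a connected complex.

Let $o:Z\to S^5$ be any map. Triple Whitehead products of the identity of $S^5$ vanish, so the Hilton–Milnor theorem gives
$$[2]\circ o=2o+w\circ o'.$$
Here $w\in\pi_9S^5$ is the Whitehead square and $o':Z\to S^9$ is a Hilton–Hopf invariant. By (E1), $2o=\Sigma^2g$ for some $g:K\to S^3$. Also $w=\Sigma(\nu_4\eta_7)$ [To, Chapter V]. Therefore $[2]\circ o$ factors through $\Sigma\gamma$, where
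$$\gamma=(\Sigma g,\ \nu_4\eta_7):W=\Sigma K\vee S^8\to S^4.$$

The composite $[4]\circ\gamma$ is null. On $\Sigma K$ this follows from (E2). On $S^8$ it holds because $[4]\circ\nu_4=4\nu_4\pm6[\iota_4,\iota_4]$ is divisible by 2, and $2\eta_7=0$. There are two consequences:

- $[8]\circ o$ is null.
- Since $\mathrm{ev}\circ v_0\gamma=\iota\circ[4]\circ\gamma$ is null, Lemma 3.2 extends $\exp$ over $P(\Sigma W)$.

By the first consequence, for every $\lambda:\Sigma\mathbb HP^{N-1}\to S^5$, the map $[8]\circ\lambda$ extends over $\Sigma\mathbb HP^{2N-1}$. Start with $\Sigma\mathbb HP^1=S^5$ and induct on $r$. This gives maps $\lambda:\Sigma\mathbb HP^{2^r-1}\to S^5$ of every degree in $8^{r-1}\mathbb Z_2$.

By the second consequence, Lemma 3.3 applies to $[2]\circ\lambda$. Since $\exp$ has degree 4, we obtain a map $\mathbb HP^{2N-1}\to Y$ of degree $8\deg\lambda$. ∎

## 8. Proofs of Theorems A and B

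We now write completions explicitly.

**Lemma 8.1** (cf. [Gr, §2]). *Let $p$ be odd, and let $k\in\mathbb Z_p$ be a nonsquare with $v_p(k)=a$. Then $C_{n_a}(k)\notin\mathbb Z_p$.*

*Proof.* Put $m=n_a$. For $0<i<m$ we have $2v_p(i)\le a$. Since $k$ is not a square, it follows that $v_p(k-i^2)=2v_p(i)$. Hence
$$v_p(C_m(k))=a+2v_p((m-1)!)-v_p((2m)!)=a-2v_p(m)-v_p\binom{2m}{m}.$$
If $a=2j$, then $v_p(m)=j$ and $v_p\binom{2m}m=1$. If $a=2j+1$, then $v_p(m)=j+1$ and $v_p\binom{2m}m=0$. In both cases the valuation is $-1$. ∎

Together with the necessity of the Feder–Gitler congruences, this also shows that Theorem C is sharp.

Suppose that $p$ is odd and $C_m(k)\in\mathbb Z_p$ for all $m\le n$. There are two cases.

- If $k=j^2$ with $j\in\mathbb Z_p$, then multiplication by $j$ on $K(\mathbb Z_p,2)$ induces Sullivan's self-map of $(\mathbb HP^\infty)^\wedge_p$, which has degree $k$.
- Otherwise, Lemma 8.1 gives $n<n_a$ for $a=v_p(k)$, and Theorem C applies to $\mathbb HP^n$.

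In both cases there is a map $\mathbb HP^n\to(\mathbb HP^\infty)^\wedge_p$ of degree $k$.

The groups $\pi_i\mathbb HP^\infty$ are finite for $i>4$. Comparing homotopy groups therefore gives homotopy pullback descriptions
$$\mathbb HP^\infty_{(p)}\simeq K(\mathbb Z_{(p)},4)\times_{K(\mathbb Z_p,4)}(\mathbb HP^\infty)^\wedge_p,$$
$$\mathbb HP^\infty\simeq K(\mathbb Z,4)\times_{K(\widehat{\mathbb Z},4)}\prod_p(\mathbb HP^\infty)^\wedge_p.$$
The first description and cellular approximation prove Theorem A.

For Theorem B, we have just constructed maps of degree $k$ at all odd primes. It remains to treat the prime 2. If $8^r$ divides $k$, use Proposition 7.1. If $k$ is odd, the evenness of $C_2(k)=k(k-1)/12$ gives $k\equiv1\pmod 8$. Then $k$ is the square of a 2-adic unit, and so is the degree of a self-map of $(\mathbb HP^\infty)^\wedge_2$ ([Su], [Re]; see [Gr, §2]).

The second pullback description assembles these maps into a map $\mathbb HP^n\to\mathbb HP^\infty$ of degree $k$. Cellular approximation deforms it into $\mathbb HP^n$. ∎
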